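\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\T}{\mathbb T^2}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\allowdisplaybreaks

\begin{document}

\title[Large solutions with stiff pressure]{Global well-posedness of two-dimensional compressible Navier-Stokes equations with stiff pressure, large data and vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional periodic barotropic Navier-Stokes equations with constant viscosities have a unique global strong solution for arbitrarily large initial data, provided the pressure law is sufficiently stiff at high densities; one example is $P(\rho)=\rho^\gamma\exp(\exp(\rho^2))$. No symmetry or compatibility condition is assumed, vacuum is allowed, and the density is bounded uniformly in time. For $P=a\rho^\gamma$ and initial densities not exceeding one, the same holds up to an energy threshold that tends to infinity with $\gamma$.
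\end{abstract}

\maketitle

\section{Introduction}

A viscous barotropic fluid on the torus $\T=\mathbb R^2/\mathbb Z^2$ is governed by
\begin{align}
\rho(u_t+(u\cdot\nabla)u)-\mu\Delta u-(\mu+\lambda)\nabla\dv u+\nabla P(\rho)&=0,\label{u}\\
\rho_t+\dv(\rho u)&=0,\label{rho}
\end{align}
with density $\rho\ge0$, velocity $u\in\mathbb R^2$ and pressure $P$. The viscosities are constants with
$$\mu>0,\qquad \mu+\lambda\ge0,$$
and the initial condition is
\begin{equation}\label{ic}
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{equation}

The local theory of this system is well developed. For positive densities see \cite{Nash,Sol,Dan}. Vacuum was admitted in \cite{CCK} under a compatibility condition on the data, which Gong, Li, Liu and Zhang \cite{GLLZ} showed to be unnecessary. Global weak solutions exist for large data \cite{Lions,FNP}. Global strong solutions are known near equilibrium \cite{MN}, for small energy \cite{HLX,LX}, and under scaling invariant smallness conditions \cite{LS,XZ}. They are also known when the bulk viscosity is large \cite{DM,LeiX}, or the adiabatic exponent is close to one \cite{HHPZ}, in a way that depends on the data. In three dimensions smooth solutions can implode \cite{MRRS}. In two dimensions an upper bound for the density prevents blow-up \cite{JW,SZ}. Such a bound was obtained for all data by Vaigant and Kazhikhov \cite{VK} when $\lambda=\rho^b$ with $b>3$. This was extended to $b>\frac43$ in \cite{HL}, and recently to $b>1$ in \cite{FJLL} and to $b=1$ in \cite{FHL,LLY}. These arguments use the growth of the viscosity with the density. For constant viscosities, we do not know of any pressure law for which global regularity has been proved for general large data.

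The aim of this paper is to prove such a result, that is, to show that for a class of pressure laws the strong solutions of the type considered in \cite{GLLZ} are global in two dimensions. The pressure is defined on $[0,\rho^*)$, where $0<\rho^*\le\infty$, and its stiffness is measured by the adiabatic exponent
$$g(r)=\frac{rP'(r)}{P(r)}.$$
We use the following conditions.
\begin{itemize}
\item[(P1)] $P\in C^1([0,\rho^*))\cap C^\infty((0,\rho^*))$, $P(0)=0$, $P>0$ on $(0,\rho^*)$, and $P(r)\to\infty$ as $r\to\rho^*$. The function $g$ is nondecreasing, and $g\ge\gamma_1$ for a constant $\gamma_1>1$.
\item[(P2)] There is $C_0\geq1$ such that $g(r')\le C_0\,g(r)$ whenever $P(r)\ge2$ and $P(r')\le P(r)^2$.
\item[(P3)] Either $\rho^*=\infty$ and $\log g(r)\ge r^\kappa$ for large $r$, with some $\kappa>1$; or $\rho^*<\infty$ and $\log g(r)\ge(\rho^*-r)^{-\kappa}$ near $\rho^*$, with some $\kappa>2$.
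\end{itemize}
The first two conditions hold for every isentropic law $a\rho^\gamma$, $\gamma>1$. The third is the stiffness assumption. For $\gamma>1$, all three hold for
$$\rho^\gamma\exp(\exp(\rho^\kappa)),\quad\kappa>1,\qquad\text{and}\qquad \rho^\gamma\exp\big(\exp((1-\rho)^{-\kappa})\big),\quad\kappa>2.$$

We write $L^r$, $W^{k,r}$ and $H^k$ for the usual spaces on $\T$, $\|\cdot\|_r$ for the norm of $L^r$, $\int f\,dx$ for the integral over $\T$, and $\bar f$ for the mean of $f$. We also set
$$\nu=2\mu+\lambda,\qquad \dot f=f_t+u\cdot\nabla f,\qquad \curl v=\partial_1v_2-\partial_2v_1.$$
The initial data are always assumed to satisfy, for some $q\in(2,\infty)$,
\begin{equation}\label{data}
\rho_0\in W^{1,q},\qquad 0\le\rho_0<\rho^*,\qquad\rho_0\not\equiv0,\qquad u_0\in H^1.
\end{equation}

Our main result reads as follows.

\begin{theorem}\label{main}
Assume {\rm(P1)--(P3)}. For all data satisfying \eqref{data}, problem \eqref{u}--\eqref{ic} has a unique solution $(\rho,u)$ on $\T\times(0,\infty)$ such that $0\le\rho<\rho^*$ and, for every $T<\infty$,
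\begin{equation}\label{class}
\begin{gathered}
\rho\in C(\T\times[0,T])\cap L^\infty(0,T;W^{1,q}),\qquad\rho_t\in L^\infty(0,T;L^2),\\
\rho u\in C([0,T];L^2),\quad u\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2),\quad\sqrt\rho\,u_t\in L^2(0,T;L^2),\\
\sqrt t\,u\in L^\infty(0,T;H^2)\cap L^2(0,T;W^{2,q}),\qquad\sqrt t\,u_t\in L^2(0,T;H^1).
\end{gathered}
\end{equation}
Moreover,
$$\sup_{t>0}\|\rho(t)\|_\infty<\rho^*,\qquad\sup_{t>0}\|u(t)\|_{H^1}<\infty.$$
If the data are smooth and $\rho_0>0$, then the solution is smooth and $\rho>0$ for all time.
\end{theorem}

The same proof applies to isentropic laws with a large exponent.

\begin{theorem}\label{power}
Let $P=a\rho^\gamma$ with $a>0$, and let $\kappa>1$. There is a constant $C$, depending only on $\mu$, $\lambda$, $a$ and $\kappa$, with the following property. If $\varepsilon\in(0,1)$ and the data satisfy \eqref{data} and
\begin{equation}\label{largegamma}
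\rho_0\le1,\qquad\|\nabla u_0\|_2\le\gamma,\qquad C\left(\frac{1+\|\sqrt{\rho_0}\,u_0\|_2^2}{\varepsilon^2}\right)^{\kappa}\le\log\gamma,
\end{equation}
then the conclusions of Theorem \ref{main} hold, and $\rho\le1+\varepsilon$ on $\T\times[0,\infty)$.
\end{theorem}

\begin{remark}
(i) In Theorem \ref{main} the viscosities and the pressure are fixed before the data are chosen. Since {\rm(P3)} concerns only high densities, the pressure may coincide with $a\rho^\gamma$ on any prescribed bounded range of densities.

(ii) Every fixed pair of data in \eqref{data} with $\rho_0\le1$ satisfies \eqref{largegamma} for large $\gamma$. Thus, in the congestion limit $\gamma\to\infty$ of Lions and Masmoudi \cite{LM}, the solutions are eventually global and strong, and $\|(\rho-1)_+\|_{L^\infty(\T\times(0,\infty))}\to0$.

(iii) We do not settle the case of a fixed power law with arbitrarily large energy. Condition {\rm(P3)} forces the pressure to grow at least doubly exponentially.
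\end{remark}

Let us describe the idea. The pressure is about $g$ times the internal energy density, so the flux of an amount $\theta$ of energy through a dyadic scale can exceed the dissipation by a factor $g\sqrt\theta$. On the other hand, the density can double only if energy travels through about $g$ dyadic scales. The two factors of $g$ cancel. Hence an accounting of the energy above each frequency, like the one of Barbato, Morandin and Romito \cite{BMR} for the slightly supercritical equations of Tao \cite{Tao}, leads only to a small energy result.

The new observation is that the pressure obeys the multiplicative equation $\dot P=-gP\dv u$, and therefore cannot be switched off abruptly. A scale through which the pressure has just moved energy retains some internal energy, and only few scales can do so at the same time. Removing these scales from the count, by a time dependent weight, gains a factor $(\log g)^\beta$ for every $\beta<\frac12$; see Proposition \ref{halve}. To avoid logarithmic losses near vacuum, frequencies are defined through a minimization problem weighted by the density.

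\section{Upper bound of the density and some a priori estimates}

In this section we consider smooth solutions with positive density, and derive estimates that do not depend on the lower bound of $\rho_0$. Conditions (P1) and (P2) are assumed throughout. We use the classical local existence and continuation theory in the following form; see \cite{Nash,Sol,Dan}.

\begin{proposition}\label{local}
For smooth data with $0<\rho_0<\rho^*$, problem \eqref{u}--\eqref{ic} has a unique smooth solution, with $0<\rho<\rho^*$, on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$ and $q>2$, then either $\rho$ leaves every compact subset of $(0,\rho^*)$, or
$$\sup_{t<T_{\max}}(\|\rho\|_{W^{1,q}}+\|u\|_{H^2})+\int_0^{T_{\max}}\|\nabla u\|_\infty\,dt=\infty.$$
\end{proposition}

Define the internal energy density $H$, and a function $G$, by
$$H(r)=r\int_0^r\frac{P(\sigma)}{\sigma^2}\,d\sigma,\qquad G(H(r))=\frac{rH'(r)}{H(r)}=1+\frac{P(r)}{H(r)}.$$
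Then
\begin{equation}\label{logrho}
\int_{H(r)}^{H(r')}\frac{dk}{kG(k)}=\log\frac{r'}{r}.
\end{equation}
We put $h=H(\rho)$ and
$$\A(v,\phi)=\int(\nu\dv v\dv\phi+\mu\curl v\curl\phi)\,dx,\qquad\D=\A(u,u),\qquad Z=\|h\|_2^2.$$
Note that $\A(v,v)$ is equivalent to $\|\nabla v\|_2^2$. The equations give $\dot h=-G(h)h\dv u$ and
\begin{equation}\label{weak}
\int\rho\dot u\cdot\phi\,dx+\A(u,\phi)=\int P\dv\phi\,dx,\qquad\frac{d}{dt}\int\Big(\frac12\rho|u|^2+h\Big)dx+\D=0.
\end{equation}

Fix $\beta\in(0,\frac12)$. Until Proposition \ref{global}, the letter $C$ denotes constants depending only on $\mu$, $\lambda$, $\gamma_1$, $C_0$ and $\beta$. A large constant $C_*$, with the same dependence, is chosen after all of them. Given
$$0<R_0<R_1<R_2<\rho^*,\qquad R_2\le4R_0,\qquad\E\ge1,$$
set $\gamma_*=g(R_0)$ and $m=\max\{1,R_2\}$. We call $(R_0,R_1,R_2,\E)$ a \emph{barrier} for the data if
\begin{gather}
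\rho_0\le R_0,\qquad\int\Big(\frac12\rho_0|u_0|^2+H(\rho_0)\Big)dx\le\E,\qquad\|\nabla u_0\|_2\le\gamma_*,\label{bar1}\\
\gamma_*\ge C_*,\qquad P(R_0)\ge\gamma_*^{10},\qquad P(R_2)\ge P(R_1)^{66},\qquad\log\frac{R_1}{R_0}\ge\frac{C_*\sqrt{m\E}}{(\log\gamma_*)^\beta}.\label{bar2}
\end{gather}
We shall prove that the density then never exceeds $R_2$.

The last inequality in \eqref{bar2} implies $m\E\le\log\gamma_*$. The system is preserved if $\rho$, $u$ and $P(r)$ are replaced by $m^{-1}\rho(x,mt)$, $mu(x,mt)$ and $mP(mr)$. This multiplies the energy by $m$. Renaming $R_i/m$ as $R_i$ and $m\E$ as $\E$, we may therefore assume, until Proposition \ref{global}, the first two inequalities of \eqref{bar1} together with
\begin{equation}\label{norm}
\begin{gathered}
R_2\le1,\qquad\gamma_*\geq C_*,\qquad1\le\E\le\log\gamma_*,\qquad\|\nabla u_0\|_2\le\gamma_*^2,\\
P(R_0)\ge\gamma_*^{10},\qquad P(R_2)\ge P(R_1)^{33},\qquad\log\frac{R_1}{R_0}\ge\frac{C_*\sqrt\E}{(\log\gamma_*)^\beta}.
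\end{gathered}
\end{equation}
The new pressure satisfies (P1). It satisfies (P2) with constant $C_0^2$ whenever $P(r)\ge\gamma_*$, which is the only range we use.

\begin{proposition}\label{law}
The function $G$ is defined and nondecreasing on $(0,\infty)$, and $G(H(r))\le g(r)$. If $r\ge R_0$ and $k=H(r)$, then
\begin{gather}
g(r)\le CG(k),\qquad g(r)^7\le k\le P(r)\le k^2,\label{law1}\\
G(k^2)\le CG(k),\qquad G(k')\le C_\alpha G(k)(1+k'/k)^\alpha\quad(k'>0,\ \alpha>0).\label{law2}
\end{gather}
\end{proposition}

\begin{proof}
Write $H(r)=\int_0^1P(r\sigma)\sigma^{-2}d\sigma$. By (P1), $\log P$ is a convex function of $\log r$. By H\"older's inequality so is $\log H$, that is, $G$ is nondecreasing. Since $P(r\sigma)\ge P(r)\sigma^{g(r)}$, we have $H\ge P/(g-1)$, that is, $G(H)\le g$.

Let $r\ge R_0$. Iterating (P2), we obtain
$$g(r)\le C\gamma_*\Big(\frac{\log P(r)}{\log P(R_0)}\Big)^{C}\le C\gamma_*\Big(\frac{P(r)}{P(R_0)}\Big)^{1/10}\le CP(r)^{1/10}\le P(r)^{1/8}.$$
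Hence $H(r)\ge P(r)^{7/8}\ge g(r)^7$; in particular $H$ is unbounded. Next choose $\sigma_1\in(0,1)$ with $P(r\sigma_1)=P(r)^{1/2}$, and put $g_1=g(r)/C_0^2\ge2$. By (P2), $P(r\sigma)\le P(r)\sigma^{g_1}$ for $\sigma_1\le\sigma\le1$. In particular $\sigma_1\ge P(r)^{-1/4}$. As $H\le P/(\gamma_1-1)$, it follows that
$$H(r)\le\frac{P(r)}{g_1-1}+\frac{H(r\sigma_1)}{\sigma_1}\le\frac{CP(r)}{g(r)}+CP(r)^{3/4}\le\frac{CP(r)}{g(r)}.$$
This proves \eqref{law1}. If $H(r')=k^2$, then $P(r')\le P(r)^4$, so $G(k^2)\le g(r')\le Cg(r)\le CG(k)$. Iteration gives $G(k')\le CG(k)(\log k'/\log k)^C$ for $k'\ge k$, and \eqref{law2} follows.
\end{proof}

With $k_*=H(R_0)$, we have in particular
\begin{equation}\label{start}
\E\le\gamma_*/C\le G(k_*)\le k_*,\qquad\D(0)\le k_*,\qquad h(\cdot,0)\le k_*.
\end{equation}

In Propositions \ref{smooth}--\ref{hoff}, $(\rho,u)$ is a smooth solution on $[0,T]$ with $0<\rho\le R_2$. For $s>0$ and a smooth vector field $v$, define at each time
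$$K_s[v]=\min_{w\in H^1}\Big\{\frac12\int\rho|v-w|^2dx+\frac1{2s}\A(w,w)\Big\}.$$
This plays the role of the kinetic energy of $v$ at frequencies above $\sqrt s$. It is nonincreasing in $s$ and at most $\frac12\int\rho|v|^2dx$. The minimizer $w=S_sv$ is the smooth solution of
\begin{equation}\label{EL}
s\int\rho(v-w)\cdot\phi\,dx=\A(w,\phi)\qquad\text{for all }\phi\in H^1.
\end{equation}

\begin{proposition}\label{smooth}
Let $w=S_sv$ and $2\le r<\infty$. Then
\begin{gather}
2sK_s[v]=\A(v,w)\le\A(v,v),\qquad\A(v-w,v-w)\le\A(v,v),\label{S1}\\
\|\nabla w\|_r\le C_rs^{1-1/r}K_s[v]^{1/2}.\label{S2}
\end{gather}
If $v=\nabla\Delta^{-1}(b-\bar b)$ for a smooth function $b$, then
\begin{equation}\label{S3}
\|\nabla w\|_r\le C_rs^{3/4-1/r}\|b\|_{4/3}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{EL}, $\A(w,v-w)=s\int\rho|v-w|^2dx\ge0$. This gives the identity and the last inequality in \eqref{S1}. The remaining one follows by taking $v$ as a competitor. Since $\rho\le1$, the elliptic estimate for \eqref{EL} gives $\|\nabla^2w\|_2\le CsK_s[v]^{1/2}$. Also $\|\nabla w\|_2\le Cs^{1/2}K_s[v]^{1/2}$, and \eqref{S2} follows from the Gagliardo-Nirenberg inequality. In the last case,
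$$2sK_s[v]=\nu\int b\dv w\,dx\le C\|b\|_{4/3}\,s^{3/4}K_s[v]^{1/2}.$$
Thus $K_s[v]^{1/2}\le Cs^{-1/4}\|b\|_{4/3}$, and \eqref{S3} follows from \eqref{S2}.
\end{proof}

We shall differentiate in time by means of the identities
\begin{equation}\label{transport}
\begin{gathered}
\frac d{dt}\int\rho f\,dx=\int\rho\dot f\,dx,\qquad\frac d{dt}\int f\,dx=\int(\dot f+f\dv u)\,dx,\\
\frac d{dt}\A(v,\phi)=\A(\dot v,\phi)+\A(v,\dot\phi)+O\Big(\int|\nabla u||\nabla v||\nabla\phi|\,dx\Big).
\end{gathered}
\end{equation}
The last one holds because the material derivative of $\partial_iv$ is $\partial_i\dot v-\partial_iu\cdot\nabla v$.

The central quantity of this section is the energy above the level $k$,
$$E_{\theta,k}(t)=K_{k/\theta}[u]+\int(h-k)_+\,dx\qquad(\theta,k>0).$$
It is nonincreasing in $k$ and nondecreasing in $\theta$. We write $\Omega_k=\Omega_k(t)=\{x:h(x,t)>k\}$.

\begin{proposition}\label{flux}
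Let $s=k/\theta$, $w=S_su$, $k\ge k_*$ and $\alpha>0$. Then $E_{\theta,k}$ is Lipschitz in time and, for almost every $t$,
\begin{equation}\label{fluxineq}
\begin{split}
\frac d{dt}E_{\theta,k}+\big(\D-2sK_s[u]\big)\le{}&C\sqrt{s\D}\,K_s[u]+CG(k)\|\min\{h,k\}\|_2\sqrt\D\\
&+C_\alpha G(k)k^{-\alpha}\int_{\Omega_k}h^{1+\alpha}|\nabla w|\,dx.
\end{split}
\end{equation}
The term in parentheses on the left is nonnegative.
\end{proposition}

\begin{proof}
Let $z=u-w$. When $K_s[u]$ is differentiated by \eqref{transport}, the terms containing $\dot w$ cancel because of \eqref{EL}. By \eqref{weak} and \eqref{S2},
\begin{align*}
\frac d{dt}K_s[u]&=\int\rho\dot u\cdot z\,dx+O\big(s^{-1}\|\nabla u\|_2\|\nabla w\|_4^2\big)\\
&=-\A(u,z)+\int P\dv z\,dx+O\big(\sqrt{s\D}\,K_s[u]\big).
\end{align*}
Here $\A(u,z)=\D-2sK_s[u]\ge0$ by \eqref{S1}. Moreover,
$$\frac d{dt}\int(h-k)_+dx=-\int_{\Omega_k}(P+k)\dv u\,dx.$$
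The sum of the two pressure terms is
$$\int(P\mathbf 1_{\Omega_k^c}-k\mathbf 1_{\Omega_k})\dv z\,dx-\int_{\Omega_k}(P+k)\dv w\,dx.$$
The function multiplying $\dv z$ is bounded in absolute value by $G(k)\min\{h,k\}$. On $\Omega_k$ we have $P+k\le G(h)h\le C_\alpha G(k)k^{-\alpha}h^{1+\alpha}$. The conclusion follows from \eqref{S1}.
\end{proof}

We call a pair $(\theta,k_0)$ \emph{admissible} if
$$k_0\ge k_*,\qquad\tfrac12G(k_0)^{-3}\le\theta\le\E,\qquad\sup_{0\le t\le T}E_{\theta,k_0}(t)\le\theta.$$
By the energy identity, $(\E,k_*)$ is admissible. For an admissible pair we write
$$\Gamma=G(k_0),\qquad\tau=\Gamma^{-16}k_0^{-1},\qquad Y=\D+Z/\theta.$$
By \eqref{start}, $\Gamma$ is as large as we wish and $\theta\le\E\le\Gamma$. Since $K_s[u]\le\D/(2s)$ and $(h-k)_+\le h^2/k$,
\begin{equation}\label{tail}
E_{\theta,k}\le\theta\min\{1,Y/k\}\qquad(k\ge k_0).
\end{equation}
Since $h\le2(h-k_0)$ on $\Omega_{2k_0}$, we have $\int_{\Omega_{2k_0}}h\,dx\le2\theta$, and therefore
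\begin{equation}\label{level}
|\Omega_k|\le\min\Big\{\frac{2\theta}k,\frac Z{k^2}\Big\},\qquad\|\min\{h,k\}\|_2^2\le2k_0\E+2\theta k\qquad(k\ge2k_0).
\end{equation}

The next proposition shows that the dissipation controls the internal energy in $L^2$, with no loss in $\Gamma$. The multiplier is a high frequency version of the test function $\nabla\Delta^{-1}b(\rho)$ used by Lions \cite{Lions}.

\begin{proposition}\label{short}
Let $(\theta,k_0)$ be admissible. For every interval $I\subset[0,T]$ with $|I|\le\tau$,
\begin{equation}\label{shortest}
\int_I\D\,dt\le C\theta,\qquad\int_IY\,dt\le C\big(\theta+\sqrt{\theta/\Gamma}\big).
\end{equation}
Moreover, for every $t\in[0,T]$ there is $t_0\in[0,t]$ such that
\begin{equation}\label{goodtime}
t-t_0\le\tau,\qquad Y(t_0)\le\Gamma^{18}k_0.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first show that
\begin{equation}\label{Zest}
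\int_IZ\,dt\le C(\theta+\Gamma^{-2})\int_I\D\,dt+C\theta^{3/2}\Gamma^{-1/2}+Ck_0\E\tau.
\end{equation}
Let $N\ge2$ be a constant to be chosen. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $k\ge Nk_0$ put
$$s=\frac k{N\theta},\qquad b=\frac k{G(k)}\chi\Big(\frac hk\Big),\qquad\varphi=\nabla\Delta^{-1}(b-\bar b),$$
$$w=S_su,\qquad y=S_s\varphi,\qquad\psi=\varphi-y,\qquad B_k=\frac\nu s\int b\dv w\,dx.$$
Note that $s\ge k_0/\theta\ge1$, so that $K_s[u]\le\min\{\theta,\D/s\}$.

Differentiate \eqref{EL}, with $v=u$, by means of \eqref{transport}. The terms with $\dot\phi$ cancel, and we get
$$s\int\rho\dot w\cdot\phi\,dx+\A(\dot w,\phi)=s\int\rho\dot u\cdot\phi\,dx+O\Big(\int|\nabla u||\nabla w||\nabla\phi|\,dx\Big).$$
For $\phi=\psi$, the left side equals $\A(\varphi,\dot w)=\nu\int b\dv\dot w\,dx$, by \eqref{EL} with $v=\varphi$. Since $|\dot b|+b|\nabla u|\le Ck\mathbf 1_{\Omega_k}|\nabla u|$, it follows that
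$$B_k'=\int\rho\dot u\cdot\psi\,dx-T_3,\qquad|T_3|\le\frac Cs\int(k\mathbf 1_{\Omega_k}+|\nabla\psi|)|\nabla u||\nabla w|\,dx.$$
By \eqref{weak}, this is the identity
\begin{equation}\label{Bk}
\int Pb\,dx=B_k'+T_1+T_2+T_3,
\end{equation}
where
$$T_1=\int P(\bar b+\dv y)\,dx,\qquad T_2=\nu\int b\dv u\,dx-\A(u,y).$$
We integrate \eqref{Bk} over $k\ge Nk_0$ against $dk/k$, and denote this integral by $\langle\,\cdot\,\rangle$. All terms vanish for $k\ge H(R_2)$.

On $\Omega_{2k}$ we have $P=(G(h)-1)h\ge G(k)k$. Hence
$$\Big\langle\int Pb\,dx\Big\rangle\ge\langle k^2|\Omega_{2k}|\rangle=\frac18\int(h^2-4N^2k_0^2)_+dx\ge\frac18(Z-2Nk_0\E).$$

Set $\sigma_k=k|\Omega_k|^{3/4}$, so that $\|b\|_{4/3}\le\sigma_k/G(k)$. By \eqref{level},
$$\sigma_k\le C\theta^{3/4}k^{1/4}\min\{1,Z/(\theta k)\}^{3/4}.$$
Splitting the integrals at $k=Z/\theta$, we find
$$\langle s^{1/4}\sigma_k\rangle\le CN^{-1/4}Z^{1/2},\qquad\langle(s/k)^{1/2}\sigma_k\rangle\le CN^{-1/2}Z^{1/4}.$$
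By \eqref{law2}, $P\le CG(k)(h+k^{-1/2}h^{3/2})$. Using \eqref{S3} with $r=2$ and $r=4$, together with $|\bar b|\le\|b\|_{4/3}$ and $s\ge1$, we obtain
$$|T_1|\le C\big(Z^{1/2}s^{1/4}+Z^{3/4}(s/k)^{1/2}\big)\sigma_k,\qquad\langle|T_1|\rangle\le CN^{-1/4}Z.$$
Since $\langle b\rangle\le h/\Gamma$ pointwise and $\|\nabla y\|_2\le Cs^{1/4}\sigma_k/\Gamma$,
$$\langle|T_2|\rangle\le C\Gamma^{-1}Z^{1/2}\D^{1/2}.$$
Next, $s|\Omega_k|\le1$ by \eqref{level}. Hence the Calder\'on-Zygmund inequality and \eqref{S3} give
$$\|k\mathbf 1_{\Omega_k}\|_4+\|\nabla\psi\|_4\le Ck|\Omega_k|^{1/4}+Cs^{1/2}k|\Omega_k|^{3/4}\le Ck|\Omega_k|^{1/4}\le C(N\theta s)^{1/2}Z^{1/4}.$$
Together with \eqref{S2}, this yields
$$|T_3|\le C(N\theta\D)^{1/2}Z^{1/4}s^{1/4}\min\{\theta,\D/s\}^{1/2},\qquad\langle|T_3|\rangle\le CN^{1/2}Z^{1/4}(\theta\D)^{3/4}.$$
Finally, \eqref{S2} with $r=2$ gives $|B_k|\le CN^{1/2}\theta(k|\Omega_k|)^{1/2}/G(k)$. By the Cauchy inequality, \eqref{logrho} and $R_2\le4R_0$,
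$$\langle|B_k|\rangle\le CN^{1/2}\theta\Big(\int_{k_0}^\infty|\Omega_k|\,dk\Big)^{1/2}\Big(\frac{\log4}\Gamma\Big)^{1/2}\le CN^{1/2}\theta^{3/2}\Gamma^{-1/2}.$$
Now fix $N$ so that $\langle|T_1|\rangle\le Z/16$. Young's inequality and integration over $I$ give \eqref{Zest}.

\textbf{Step 2.} Apply \eqref{fluxineq} with $k=k_0$ and $\alpha=\frac12$, and use \eqref{S2} with $r=4$. Since $\frac12\Gamma^{-3}\le\theta\le\E\le\Gamma$,
\begin{align*}
\frac d{dt}E_{\theta,k_0}+\D&\le2k_0+C\Gamma(k_0\E\D)^{1/2}+C\Gamma(k_0/\theta)^{1/4}Z^{3/4}\\
&\le\frac12\D+\Gamma^{-2}Z+C\Gamma^{13}k_0.
\end{align*}
We integrate over $I$ and use $0\le E_{\theta,k_0}\le\theta$, $\Gamma^{13}k_0\tau\le2\theta$ and \eqref{Zest}. The result is
$$\int_I\D\,dt\le C\theta+C\Gamma^{-1}\int_I\D\,dt,$$
which proves the first bound in \eqref{shortest}. The second then follows from \eqref{Zest}, because $k_0\E\tau/\theta\le\Gamma^{-2}\le\sqrt{2\theta/\Gamma}$.

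In particular $\int_IY\,dt\le C\Gamma$, which gives \eqref{goodtime} if $t\ge\tau$. If $t<\tau$ we take $t_0=0$, since $Y(0)\le k_*+k_*\E/\theta\le3\Gamma^4k_0$ by \eqref{start}.
\end{proof}

The factor $(\log\Gamma)^{-\beta}$ in the following proposition is what allows large energy. By \eqref{logrho}, the left side of \eqref{cost} is an increment of the logarithm of the density.

\begin{proposition}\label{halve}
There is a constant $C_1$, depending only on $\mu$, $\lambda$, $\gamma_1$, $C_0$ and $\beta$, with the following property. If $(\theta,k_0)$ is admissible and
\begin{equation}\label{cost}
\int_{k_0}^{k_2}\frac{dk}{kG(k)}\ge C_1\Big(\frac{\sqrt\theta}{(\log\Gamma)^\beta}+\frac1{\sqrt\Gamma}\Big),
\end{equation}
then $E_{\theta,k_2}\le\theta/2$ on $[0,T]$.
\end{proposition}

\begin{proof}
Write $E_k=E_{\theta,k}$, and set
$$L=\tfrac14\log\Gamma,\qquad\eta=1/L,\qquad k_1=\Gamma^{18}k_0.$$
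Then $\int_{k_0}^{k_1}dk/(kG(k))\le\Gamma^{-1/2}$, so $k_2>k_1$ if $C_1>1$. Let
$$\zeta(\xi)=\min\big\{1,\big(1+L^{-1}\log(\xi/\eta)\big)_+\big\}.$$
This function vanishes for $\xi\le\eta\Gamma^{-1/4}$, equals one for $\xi\ge\eta$, and satisfies $0\le\xi\zeta'(\xi)\le1/L$. For $k\ge k_1$ define
$$f_k(t)=\min\Big\{1,\frac k{\eta\theta}\int\zeta(h/k)^2dx\Big\},\qquad J(t)=\int_{k_1}^{k_2}(1-f_k)E_k^2\,\frac{dk}{kG(k)}.$$
These functions are Lipschitz in time. We need three properties of $f_k$.

\emph{The weight removes few levels.} Since $\eta\Gamma^{-1/4}k_1\ge k_0$,
\begin{equation}\label{few}
\int_{k_1}^\infty f_k\frac{dk}{kG(k)}\le\frac1{\Gamma\eta\theta}\int_{k_1}^\infty|\Omega_{\eta\Gamma^{-1/4}k}|\,dk\le\frac{\Gamma^{-3/4}}{\eta^2\theta}\int(h-k_0)_+dx\le\Gamma^{-1/2}.
\end{equation}

\emph{The weight changes slowly.} Since $\dot h=-G(h)h\dv u$, the material derivative of $\zeta(h/k)$ is bounded by $L^{-1}G(k)|\dv u|$. As $G(k)\ge L$, we obtain
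$$\Big|\frac d{dt}\int\zeta(h/k)^2dx\Big|\le CL^{-1}G(k)\|\zeta(h/k)\|_2\sqrt\D.$$
Where $f_k<1$ we have $\|\zeta(h/k)\|_2^2\le\eta\theta/k$, and $f_k'=0$ at almost every other time. Hence
\begin{equation}\label{slow}
|f_k'|\le CG(k)L^{-1/2}\theta^{-1/2}(kY)^{1/2}.
\end{equation}

\emph{The flux through the remaining levels is small.} Suppose that $f_k(t)<1$. Then $|\Omega_k|\le|\Omega_{\eta k}|\le\eta\theta/k$. By \eqref{level} and $k_0\E\le\eta\theta k_1$,
$$\|\min\{h,k\}\|_2^2\le\|\min\{h,\eta k\}\|_2^2+k^2|\Omega_{\eta k}|\le C\eta\theta k.$$
Take $\alpha=(1-2\beta)/3$, so that $\frac{1+\alpha}2+\beta+\alpha=1$, and let $w=S_{k/\theta}u$. H\"older's inequality and \eqref{S2} with $r=1/\alpha$ give
\begin{align*}
k^{-\alpha}\int_{\Omega_k}h^{1+\alpha}|\nabla w|\,dx&\le Ck^{-\alpha}(\theta Y)^{\frac{1+\alpha}2}\Big(\frac{\eta\theta}k\Big)^\beta\Big(\frac k\theta\Big)^{1-\alpha}\theta^{1/2}\\
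&=C\eta^\beta\theta^{1/2}Y\Big(\frac kY\Big)^{\frac{1-\alpha}2}.
\end{align*}
The first term on the right of \eqref{fluxineq} is at most $C(\theta kY)^{1/2}$. Thus, at almost every time when $f_k<1$,
\begin{equation}\label{small}
E_k'\le CG(k)L^{-\beta}\theta^{1/2}Y\Big[\Big(\frac kY\Big)^{\frac12}+\Big(\frac kY\Big)^{\frac{1-\alpha}2}\Big].
\end{equation}

We now differentiate $J$, use \eqref{tail}, \eqref{slow} and \eqref{small}, and substitute $\xi=k/Y$:
$$J'\le CL^{-\beta}\theta^{3/2}Y\int_0^\infty\min\{1,\xi^{-1}\}\big(\xi^{\frac12}+\xi^{\frac{1-\alpha}2}\big)\frac{d\xi}\xi\le CL^{-\beta}\theta^{3/2}Y.$$
Given $t$, choose $t_0$ as in \eqref{goodtime}. Then $Y(t_0)\le k_1$, so $J(t_0)\le\theta^2/\Gamma$ by \eqref{tail}. It follows from \eqref{shortest} that
$$J(t)\le C\theta^2\big(\theta^{1/2}L^{-\beta}+\Gamma^{-1/2}\big).$$
On the other hand, the monotonicity of $E_k$ and \eqref{few} give
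$$J(t)\ge E_{k_2}(t)^2\Big(\int_{k_0}^{k_2}\frac{dk}{kG(k)}-2\Gamma^{-1/2}\Big).$$
The conclusion follows if $C_1$ is large enough.
\end{proof}

We next record the estimates of Hoff \cite{Hoff} and Desjardins \cite{Des} for the effective viscous flux $F=\nu\dv u-P$ and the vorticity $\omega=\curl u$, keeping track of the stiffness.

\begin{proposition}\label{hoff}
Suppose that $g(\rho)\le\Lambda$ on $\T\times[0,T]$. There is a function $X(t)$ with
\begin{gather}
C^{-1}(\D+\|F\|_2^2)\le X\le C(\D+\Lambda^2Z),\label{X1}\\
X'+\|\sqrt\rho\,\dot u\|_2^2+\|P\|_3^3\le C(1+\Lambda^2X)X.\label{X2}
\end{gather}
If $X\le Q$ on $[0,T]$ for a constant $Q\ge\Lambda^2$, then for $[t_1,t_2]\subset[0,T]$ with $t_2-t_1\le1$,
\begin{gather}
\sup_{[t_1,t_2]}(t-t_1)\|\sqrt\rho\,\dot u\|_2^2+\int_{t_1}^{t_2}\big(\|\sqrt\rho\,\dot u\|_2^2+(t-t_1)\|\nabla\dot u\|_2^2\big)dt\le CQ^5,\label{X3}\\
\int_{t_1}^{t_2}\|F\|_\infty\,dt\le CQ^2(t_2-t_1)^{1/3}.\label{X4}
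\end{gather}
\end{proposition}

\begin{proof}
The momentum equation reads $\rho\dot u=\nabla F+\mu\nabla^\perp\omega$, where $\nabla^\perp=(-\partial_2,\partial_1)$. Thus, for $1<r<\infty$,
$$\|\nabla F\|_r+\|\nabla\omega\|_r\le C_r\|\rho\dot u\|_r,\qquad\|\nabla u\|_r\le C_r(\|F\|_r+\|\omega\|_r+\|P\|_r).$$
Multiply the momentum equation by $\dot u$, and use
$$\nu\dv\dot u=\dot F-g(\rho)P\dv u+\nu\,\partial_iu_j\partial_ju_i,\qquad\curl\dot u=\dot\omega+\omega\dv u.$$
This gives
$$\frac d{dt}\int\Big(\frac{F^2}\nu+\mu\omega^2\Big)dx+2\|\sqrt\rho\,\dot u\|_2^2\le C\Lambda(\|F\|_3^3+\|\omega\|_3^3+\|P\|_3^3).$$
For $n=2,3$ let $H_n(r)=r\int_0^rP(\sigma)^n\sigma^{-2}d\sigma$. By (P1), $P^n/(n\Lambda)\le H_n(\rho)\le\min\{P^n,P^{n-1}h\}$. Furthermore,
\begin{equation}\label{Hn}
\frac d{dt}\int H_n(\rho)\,dx=-\frac1\nu\int P^n(P+F)\,dx\le-\frac1{2\nu}\|P\|_{n+1}^{n+1}+C\|F\|_{n+1}^{n+1}.
\end{equation}
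Let $X=\int(F^2/\nu+\mu\omega^2+C'\Lambda H_2(\rho))\,dx$, with a large constant $C'$. Then \eqref{X1} holds, since $P\le\Lambda h$. By the Gagliardo-Nirenberg inequality,
$$\|F\|_3^3+\|\omega\|_3^3\le CX(\|\sqrt\rho\,\dot u\|_2+X^{1/2}),$$
and \eqref{X2} follows. If $X\le Q$, then \eqref{X2} implies
\begin{equation}\label{X5}
\int_{t_1}^{t_2}(\|\sqrt\rho\,\dot u\|_2^2+\|P\|_3^3)\,dt\le CQ^3.
\end{equation}

Differentiating the first identity in \eqref{weak} by means of \eqref{transport}, we find
$$\int\rho\ddot u\cdot\phi\,dx+\A(\dot u,\phi)=O\Big(\int(|\nabla u|+\Lambda P)|\nabla u||\nabla\phi|\,dx\Big).$$
Take $\phi=\dot u$, and let $W=\|\sqrt\rho\,\dot u\|_2^2+C'\Lambda^2\int H_3(\rho)\,dx$. By \eqref{Hn} with $n=3$,
$$W'+\A(\dot u,\dot u)\le C\Lambda^2(\|F\|_4^4+\|\omega\|_4^4)\le CQ^2(\|\sqrt\rho\,\dot u\|_2^2+Q).$$
Multiplying by $t-t_1$ and using \eqref{X5}, we obtain \eqref{X3}.

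Let $c$ be the mean of $\dot u$. Since $\int\rho\dot u\,dx=0$, Jensen's inequality gives $\int\rho|c|^rdx\le\int\rho|\dot u-c|^rdx$. Hence
\begin{equation}\label{rhodot}
\|\rho\dot u\|_r\le2\|\dot u-c\|_r\le C_r\|\nabla\dot u\|_2\qquad(2\le r<\infty).
\end{equation}
Therefore
$$\|F\|_\infty\le C\|F\|_2+C\|F\|_2^{1/3}\|\nabla F\|_4^{2/3}\le CQ^{1/2}+CQ^{1/6}\|\nabla\dot u\|_2^{2/3}.$$
By H\"older's inequality and \eqref{X3}, $\int_{t_1}^{t_2}\|\nabla\dot u\|_2^{2/3}dt\le CQ^{5/3}(t_2-t_1)^{1/3}$. This proves \eqref{X4}.
\end{proof}

We can now remove the a priori assumption $\rho\le R_2$.

\begin{proposition}\label{bound}
Under \eqref{norm}, the solution given by Proposition \ref{local} satisfies $\rho\le R_2$ on $[0,T_{\max})$. The bounds $\D\le CQ$ and \eqref{X3} hold on this interval, with a constant $Q\le H(R_1)^4$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We define pairs $(\theta_j,\ell_j)$, independently of the solution. Let $\theta_j=2^{-j}\E$, $\ell_0=k_*$ and $\Gamma_j=G(\ell_j)$. As long as $\theta_j\ge\Gamma_j^{-3}$, define $\ell_{j+1}$ by
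$$\int_{\ell_j}^{\ell_{j+1}}\frac{dk}{kG(k)}=C_1\Big(\frac{\sqrt{\theta_j}}{(\log\Gamma_j)^\beta}+\frac1{\sqrt{\Gamma_j}}\Big).$$
For such $j$ we have $\Gamma_j^{-1/2}\le\Gamma_0^{-1/4}\theta_j^{1/12}$. Hence every partial sum of the right sides is at most
$$C\sqrt\E\,(\log\gamma_*)^{-\beta}\le\log(R_1/R_0),$$
if $C_*$ is large. By \eqref{logrho}, the $\ell_j$ are well defined and $\ell_j\le H(R_1)$. In particular the $\Gamma_j$ are bounded, and the construction stops after finitely many steps. Let $(\theta,k)$ be the last pair and $\Gamma=G(k)$. Then
$$\tfrac12\Gamma^{-3}\le\theta<\Gamma^{-3},\qquad k_*\le k\le H(R_1).$$
By Proposition \ref{halve}, induction, and the monotonicity of $E_{\theta,k}$ in $\theta$, all these pairs are admissible on any interval $[0,T]$ on which $\rho\le R_2$.

\textbf{Step 2.} By \eqref{law1}, $P(\rho_0)\le k^2$. Let $T<T_{\max}$ be such that $P(\rho)\le k^{33}$ on $[0,T]$. Since $k^{33}\le P(R_1)^{33}\le P(R_2)$, we have $\rho\le R_2$ there, and $(\theta,k)$ is admissible. By \eqref{law1} and \eqref{law2},
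$$g(\rho)\le CG(k^{33})\le C\Gamma=:\Lambda.$$
Given $t\le T$, choose $t_0$ as in \eqref{goodtime}. By \eqref{X1}, \eqref{shortest} and $\theta<\Gamma^{-3}$,
$$\int_{t_0}^t\Lambda^2X\,dt'\le C\Gamma^2\theta+C\Gamma^4\theta\big(\theta+\sqrt{\theta/\Gamma}\big)\le C,\qquad X(t_0)\le CY(t_0)\le C\Gamma^{18}k.$$
Gronwall's inequality for \eqref{X2}, together with $\Gamma^7\le k$, gives
$$X(t)\le C\Gamma^{18}k\le k^4=:Q.$$
Clearly $Q\ge\Lambda^2$.

Along a particle path, $\nu\frac d{dt}\log\rho=-P-F$. Put $p=Q^8$, which exceeds $P(\rho_0)$. Suppose that on some path $P=p$ at time $t_1$ and $P\ge p$ on $[t_1,t_2]\subset[0,T]$, and let $\delta=t_2-t_1$. Applying \eqref{X4} on subintervals of length at most one, we get along this path
$$\nu\log\frac{\rho(t_2)}{\rho(t_1)}\le CQ^2(\delta^{1/3}+\delta)-p\delta\le CQ^3p^{-1/2}=\frac CQ.$$
Hence $\log(P(t_2)/p)\le C\Lambda/Q\le\log2$. We conclude that $P(\rho)\le2k^{32}<k^{33}$ on $[0,T]$. By continuity, the assumption $P(\rho)\le k^{33}$ holds for every $T<T_{\max}$, and the proposition follows.
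\end{proof}

We close the section by returning to the original variables.

\begin{proposition}\label{global}
Let $(\rho_0,u_0)$ be smooth, with $\rho_0>0$, and let $(R_0,R_1,R_2,\E)$ be a barrier for these data. Then $T_{\max}=\infty$ and $\rho\le R_2$. For every $T<\infty$ and $q\in(2,\infty)$,
\begin{align*}
\sup_{0\le t\le T}\big(\|\rho\|_{W^{1,q}}+\|\rho_t\|_2+\|u\|_{H^1}+\sqrt t\,\|u\|_{H^2}\big)&\le C,\\
\int_0^T\big(\|u\|_{H^2}^2+\|\sqrt\rho\,u_t\|_2^2+\|(\rho u)_t\|_2^2+t\|u\|_{W^{2,q}}^2+t\|u_t\|_{H^1}^2\big)dt&\le C.
\end{align*}
Here $C$ depends only on $\mu$, $\lambda$, $P$, $\beta$, $q$, $T$, the barrier, an upper bound of $\|\nabla\rho_0\|_q$ and a positive lower bound of $\int\rho_0\,dx$. The bound for $\|u\|_{H^1}$ is independent of $T$.
\end{proposition}

\begin{proof}
We work on $[0,T]\cap[0,T_{\max})$. By Proposition \ref{bound}, $\rho\le R_2$, $\|\nabla u\|_2$ is bounded independently of $T$, and
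\begin{equation}\label{acc}
\sup_tt\|\sqrt\rho\,\dot u\|_2^2+\int\big(\|\sqrt\rho\,\dot u\|_2^2+t\|\nabla\dot u\|_2^2\big)dt\le C.
\end{equation}
Conservation of mass and the Poincar\'e inequality give
\begin{equation}\label{poinc}
\|v\|_{H^1}\le C(\|\sqrt\rho\,v\|_2+\|\nabla v\|_2).
\end{equation}
This bounds $\|u\|_{H^1}$ and $\int t\|\dot u\|_{H^1}^2dt$. Interpolating between $L^2$ and $L^{2q}$ and using \eqref{rhodot}, we have, for some $\vartheta\in(0,1)$,
$$\int\|\rho\dot u\|_q\,dt\le C\int\|\sqrt\rho\,\dot u\|_2^{1-\vartheta}\big(\sqrt t\,\|\nabla\dot u\|_2\big)^\vartheta t^{-\vartheta/2}dt\le C.$$

The field $U=u-\nu^{-1}\nabla\Delta^{-1}(P-\bar P)$ solves $\mu\Delta U+(\mu+\lambda)\nabla\dv U=\rho\dot u$. Elliptic estimates, and the logarithmic estimate for singular integrals \cite{BKM} applied to the bounded function $P$, give
\begin{align}
\|\nabla^2u\|_r&\le C(\|\rho\dot u\|_r+\|\nabla\rho\|_q),\qquad r\in\{2,q\},\label{ell}\\
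\|\nabla u\|_\infty&\le C\|\rho\dot u\|_q+C\log(2+\|\nabla\rho\|_q).\notag
\end{align}
From \eqref{rho},
$$\frac d{dt}\|\nabla\rho\|_q\le C\|\nabla u\|_\infty\|\nabla\rho\|_q+C\|\nabla^2u\|_q.$$
Thus $y=\log(2+\|\nabla\rho\|_q)$ satisfies $y'\le C(y+\|\rho\dot u\|_q)$. It follows that $\|\nabla\rho\|_q$ and $\int\|\nabla u\|_\infty dt$ are bounded. The other estimates now follow from \eqref{acc}, \eqref{rhodot}, \eqref{ell}, equation \eqref{rho}, and
$$\|(u\cdot\nabla)u\|_2\le C\|u\|_{H^1}\|u\|_{H^2},\qquad\|(u\cdot\nabla)u\|_{H^1}\le C\|u\|_{H^2}^2.$$
Finally, $\rho\ge(\min\rho_0)\exp(-\int\|\dv u\|_\infty dt)$. By Proposition \ref{local}, $T_{\max}=\infty$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{power}}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We treat uniqueness first.

\textbf{Uniqueness.} We follow the time weighted argument of \cite{Li,GLLZ}. Let $(\rho_1,u_1)$ and $(\rho_2,u_2)$ be two solutions in the class \eqref{class} with the same data, and fix $T<\infty$. On $[0,T]$ both densities take values in a compact subset of $[0,\rho^*)$, where $P$ is Lipschitz. Since $\|\nabla u_i\|_\infty\le C\|\nabla u_i\|_2^{1-\vartheta}\|\nabla^2u_i\|_q^\vartheta$ with $\vartheta<1$, we have $\nabla u_i\in L^1(0,T;L^\infty)$. The acceleration $\dot u_2=\partial_tu_2+(u_2\cdot\nabla)u_2$ satisfies $\sqrt t\,\dot u_2\in L^2(0,T;H^1)$.

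The differences $\sigma=\rho_1-\rho_2$ and $v=u_1-u_2$ solve
\begin{gather*}
\sigma_t+\dv(\sigma u_1)=-v\cdot\nabla\rho_2-\rho_2\dv v,\\
\rho_1(v_t+(u_1\cdot\nabla)v)-\mu\Delta v-(\mu+\lambda)\nabla\dv v\\
=-\sigma\dot u_2-\rho_1(v\cdot\nabla)u_2-\nabla(P(\rho_1)-P(\rho_2)).
\end{gather*}
The right side of the first equation is bounded in $L^2$ by $C\|v\|_{H^1}$. Hence
$$\|\sigma(t)\|_2^2\le C\Big(\int_0^t\|v\|_{H^1}dt'\Big)^2\le Ct\int_0^t\|v\|_{H^1}^2dt'.$$
Testing the second equation with $v$ and using \eqref{poinc}, we get, for some $c>0$,
$$\frac d{dt}\|\sqrt{\rho_1}\,v\|_2^2+c\|v\|_{H^1}^2\le C(1+\|\nabla u_2\|_\infty)\|\sqrt{\rho_1}\,v\|_2^2+C(1+\|\dot u_2\|_4^2)\|\sigma\|_2^2.$$
Therefore $y(t)=\|\sqrt{\rho_1}\,v\|_2^2+c\int_0^t\|v\|_{H^1}^2dt'$ satisfies
$$y'\le C(1+\|\nabla u_2\|_\infty+t\|\dot u_2\|_4^2)\,y,$$
with an integrable coefficient. Moreover,
$$\|\sqrt{\rho_1}\,v\|_2^2=\int(\rho_1u_1-\rho_2u_2-\sigma u_2)\cdot v\,dx\longrightarrow0\qquad\text{as }t\to0.$$
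Thus $y\equiv0$, and the two solutions coincide.

\textbf{Existence.} Let
$$\E=1+\int\Big(\frac12\rho_0|u_0|^2+H(\rho_0)\Big)dx.$$
We first construct a barrier. If $\rho^*=\infty$, let $r_j=2^j$ and choose $\beta<\frac12$ with $\kappa\beta>\frac12$. If $\rho^*<\infty$, let $r_j=(1-2^{-j})\rho^*$ and choose $\beta<\frac12$ with $\kappa\beta>1$. In both cases (P3) gives
$$g(r_j)\to\infty,\qquad\frac{(\log g(r_j))^\beta}{\sqrt{\max\{1,r_{j+2}\}}}\,\log\frac{r_{j+1}}{r_j}\to\infty.$$
By (P2), $g\le C(\log P)^C$ near $\rho^*$, so $P(r_j)\ge g(r_j)^{10}$ for large $j$. Next,
$$\log P(r_{j+1})-\log P(r_j)\ge g(r_j)\log\frac{r_{j+1}}{r_j},$$
so by (P3) the sequence $\log P(r_j)$ grows faster than every geometric sequence. Consequently $P(r_{j+2})\ge P(r_{j+1})^{66}$ for infinitely many $j$. For such a $j$, sufficiently large, $(R_0,R_1,R_2)=(r_j,r_{j+1},r_{j+2})$ satisfies \eqref{bar1} and \eqref{bar2}, with $\|\rho_0\|_\infty<R_0$.

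Let $\phi_n$ be standard mollifiers, $\rho_0^n=\rho_0*\phi_n+\frac1n$ and $u_0^n=u_0*\phi_n$. For large $n$, $(R_0,R_1,R_2,\E)$ is a barrier for $(\rho_0^n,u_0^n)$. Proposition \ref{global} gives global smooth solutions $(\rho^n,u^n)$ with $\rho^n\le R_2$, and its estimates hold uniformly in $n$. By the Aubin-Lions lemma and a diagonal argument, a subsequence satisfies
$$\rho^n\to\rho\ \text{ in }C(\T\times[0,T]),\qquad u^n\to u\ \text{ in }C([\delta,T];H^1),$$
and $u^n_t\rightharpoonup u_t$, $\nabla^2u^n\rightharpoonup\nabla^2u$ in $L^2(\T\times(\delta,T))$, for all $0<\delta<T<\infty$. Hence $(\rho,u)$ solves \eqref{u}--\eqref{rho}, with $0\le\rho\le R_2$ and $\rho|_{t=0}=\rho_0$. The estimates of Proposition \ref{global} pass to the limit by lower semicontinuity. The bound on $(\rho^nu^n)_t$ gives $\|\rho^nu^n(t)-\rho_0^nu_0^n\|_2\le C\sqrt t$. It follows that $\rho u\in C([0,T];L^2)$ and $\rho u|_{t=0}=\rho_0u_0$. This proves \eqref{class} and the bounds that are uniform in time.

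For smooth data with $\rho_0>0$, Proposition \ref{global} applies directly, and the last assertion follows from uniqueness.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{power}}]
In the preceding proof, (P3) was used only to construct a barrier. For $\gamma\ge2$, the law $a\rho^\gamma$ satisfies (P1) and (P2) with $\gamma_1=2$ and $C_0=1$. We take $\beta=1/(2\kappa)$, so that $C_*$ depends only on $\mu$, $\lambda$ and $\kappa$. Let $\E$ be as above, and set
$$R_0=(1+\varepsilon)^{1/200},\qquad R_1=(1+\varepsilon)^{1/100},\qquad R_2=1+\varepsilon.$$
Then \eqref{bar1} holds, with $\|\rho_0\|_\infty<R_0$, and
$$\gamma_*=\gamma,\qquad m\le2,\qquad\E\le1+a+\|\sqrt{\rho_0}\,u_0\|_2^2,\qquad\log\frac{R_1}{R_0}\ge\frac\varepsilon{400}.$$
Hence the first and last inequalities in \eqref{bar2} follow from \eqref{largegamma} when $C$ is large. The other two read
$$\log a+\frac\gamma{200}\log(1+\varepsilon)\ge10\log\gamma,\qquad\frac{34}{100}\,\gamma\log(1+\varepsilon)\ge65\log a.$$
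They also hold when $C$ is large, because \eqref{largegamma} implies $\log\gamma\ge C$ and $\varepsilon\ge(\log\gamma)^{-1/2}$. Thus $(R_0,R_1,R_2,\E)$ is a barrier, and the proof of Theorem \ref{main} yields a unique global solution with $\rho\le1+\varepsilon$.
\end{proof}

\end{document}
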